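\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
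\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cont}{\operatorname{cont}}
\newcommand{\pr}{\operatorname{pr}}

\title[Reflective algebras at roots of unity]{Reflective algebras at roots of unity\\ and the De Concini--Kac--Procesi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Concini, Kac and Procesi attached a conjugacy class $C$ to each simple module of a quantum group at a root of unity of odd order $\ell$. They conjectured that $\ell^{\frac12\dim C}$ divides the dimension of the module. Our first result proves this whenever $\ell$ is prime to the bad primes of the root system, and so for every odd $\ell$ in the classical types. Earlier general proofs place further restrictions on $\ell$.

The quantum group sees only the big cell of the algebraic group $G$, while the reflective algebra, which represents quantum $K$-matrices, lives over all of $G$. Our second result extends the divisibility to modules over the reflective algebra at every point of $G$. It follows that the Frobenius part of a scalar $K$-matrix lies in a spherical conjugacy class.
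\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Quantum groups at roots of unity and Lie algebras in positive characteristic have closely parallel representation theories. Both algebras are finite over a large central subalgebra, and the dimension of a simple module reflects the geometry of its central character:
\begin{enumerate}
\item A simple module of a reductive Lie algebra in characteristic $p$ determines a coadjoint orbit $\mathbb{O}$. Kac and Weisfeiler conjectured that $p^{\frac12\dim\mathbb{O}}$ divides its dimension. Premet \cite{Pre} proved this in good characteristic, under standard hypotheses on the group.
\item A simple module of the quantum group $U_\eps(\mathfrak g)$, with $\eps$ of odd order $\ell$, determines a conjugacy class $C$ in the simply connected group $G$. In 1992, De Concini, Kac and Procesi \cite{DKP1} conjectured that $\ell^{\frac12\dim C}$ divides its dimension.
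\end{enumerate}

The conjecture in (2) was first proved for particular families: regular classes \cite{DKP2}, type $A$ with $\ell$ prime \cite{Can}, and spherical classes \cite{CCC}. Two general methods are known. Sevostyanov \cite{Sev1,Sev2} proved the conjecture by means of $q$-W-algebras, under additional arithmetic restrictions on $\ell$ that depend on a Weyl group element attached to $C$. Localization on the quantum flag variety, in the style of \cite{BMR}, was used by Kremnizer \cite{Kre} and developed by Tanisaki \cite{Tan}; it too requires further hypotheses on $\ell$. To our knowledge, neither method reaches the full range of Premet's theorem.

The class $C$ has a natural description in terms of $K$-matrices. Laugwitz, Walton and Yakimov \cite{LWY} showed that the reflective center of a module category is represented by a {\it reflective algebra}, and that the reflective algebra of the ground field is initial among quasitriangular comodule algebras. For a quantum group this initial object $R$ is the reflection equation algebra, or Majid's transmuted dual \cite{Maj,KS}. At a root of unity, $R$ contains $\C[G]$ in its center. The $K$-matrix $\mathcal R_{21}\mathcal R$ of $U_\eps(\mathfrak g)$ gives a map $R\to U_\eps(\mathfrak g)$, and $C$ is the class of the point of $G$ at which $\C[G]$ acts. Only points of the big cell $B^-B$ arise in this way, but $R$ has modules at every point of $G$. We are thus led to two questions:
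\begin{enumerate}
\item[(Q1)] Does the conjecture hold for every good $\ell$, just as Premet's theorem holds for every good $p$?
\item[(Q2)] What is its extension to modules over the reflective algebra at an arbitrary point of $G$?
\end{enumerate}

We answer (Q1) affirmatively and give an answer to (Q2). All algebras are over $\C$, and $G$ is simple and simply connected. The integer $\ell>1$ is odd, and is prime to $3$ in type $G_2$. It is {\it good} if no bad prime of $G$ divides it.

\medskip

\noindent{\bf Theorem A} (Theorem~\ref{thm:main}){\bf .} {\it Let $M$ be a simple module over the simply connected De Concini--Kac quantum group $U_\eps(\mathfrak g)$, with conjugacy class $C$.
\begin{enumerate}[\upshape(a)]
\item If $\ell$ is good, then $\ell^{\frac12\dim C}$ divides $\dim M$. In types $A$, $B$, $C$, $D$ this covers every odd $\ell>1$.
\item For any $\ell$, the number $\ell^{\frac12\dim C}$ divides $c\cdot\dim M$, where $c$ depends only on $G$ and has only bad prime factors.
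\end{enumerate}}

\medskip

For the next two results, assume that $\ell$ is good and prime to the order of the center of $G$. The second condition matters only in type $A$.

\medskip

\noindent{\bf Theorem B} (Theorem~\ref{thm:all}){\bf .} {\it Let $g\in B^-wB$ have conjugacy class $C$. If $\C[G]$ acts on a finite-dimensional $R$-module $M$ by evaluation at $g$, then $\dim M$ is divisible by}
\[
\ell^{\frac12\left(\dim C-l(w)-\rk(1-w)\right)}.
\]

\noindent{\bf Corollary C} (Corollary~\ref{cor:spherical}){\bf .} {\it If $\dim M$ is not divisible by $\ell$ in Theorem~B, then $C$ is spherical. This applies in particular to scalar $K$-matrices, that is, to one-dimensional $R$-modules.}

\medskip

The case $w=1$ of Theorem~B is the conjecture, and the proofs treat that case first. We move $M$ by conjugation to obtain a family of modules over an orbital variety $\cV$ of dimension $\frac12\dim C$. We then compute the Hilbert series of this family twice, over the positive part of the quantum group and over its $\ell$-center. The comparison shows that $\ell^{\dim\cV}$ divides $\dim M$ times the content of the multidegree of $\cV$, up to the degree of a field extension. The main point is to choose $\cV$ so that the content and the degree involve only bad primes. The other Bruhat cells are reached through the adjoint coaction on the reflective algebra.

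Comparing multiplicities over an algebra and over its Frobenius center is a known device for large $p$; see \cite{BMR,Tik}. Multidegrees of orbital varieties are Joseph's polynomials \cite{Jos}. The adjoint coaction is used to relate $*$-representations of reflection equation algebras in \cite{DM}.

We do not settle the conjecture when $\ell$ is divisible by $3$ in types $F_4,E_6,E_7,E_8$, or by $5$ in type $E_8$. There we obtain only Theorem~A(b).

\section{Preliminaries on quantum groups at roots of unity}\label{sec:prelim}

This section contains the background that we use. Notation is fixed in Section~\ref{sec:notation}, the De Concini--Kac algebra is recalled in Section~\ref{sec:DK}, and multidegrees are recalled in Section~\ref{sec:mdeg}.

\subsection{Standing notation and hypotheses}\label{sec:notation}
\begin{itemize}
\item $B=TN$ and $B^-$ are opposite Borel subgroups of $G$. We put $\overline T=T/Z(G)$, and write $h.x=hxh^{-1}$.
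\item $\Phi\supset\Phi^+$ are the roots and positive roots, $\nu=|\Phi^+|$, and $W$ is the Weyl group. The simple roots are $\alpha_i$ and the fundamental weights are $\omega_i$.
\item $Q\subset\Lambda$ are the root and weight lattices. Short roots have square length $2$, so $(\alpha_i,\omega_j)=d_i\delta_{ij}$ with $d_i\in\{1,2,3\}$. For a field $E\supset\C$ we have $\overline T(E)=\Hom(Q,E^\times)$.
\item A prime $p$ is {\it bad} if $Q/\Z\Psi$ has $p$-torsion for some $\Psi\subset\Phi$; see \cite{SS}. There are none in type $A$. The bad primes are $2$ in types $B,C,D$; they are $2,3$ in types $G_2,F_4,E_6,E_7$; and they are $2,3,5$ in type $E_8$.
\item $\eps$ is a primitive $\ell$-th root of unity. By our hypothesis on $\ell$, each $d_i$ is prime to $\ell$.
\item For $s\in T$, conjugation by $T$ gives a $Q$-grading of $\C[sN]$. We normalize it so that the coordinate on the root subgroup of $\beta$ has degree $\beta$.
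\end{itemize}

\subsection{The De Concini--Kac algebra}\label{sec:DK}
Let $U=U_\eps(\mathfrak g)$ be generated by $E_i$, $F_i$ and $K_\lambda$, for $\lambda\in\Lambda$, with the usual relations. It is $Q$-graded, and $K_\lambda aK_\lambda^{-1}=\eps^{(\lambda,\beta)}a$ for $a$ of degree $\beta$. Let $E_\beta,F_\beta$ be the root vectors, and let $U^+$ be the subalgebra generated by the $E_i$. Put
\[
Z_0=\C[E_\beta^\ell,\,F_\beta^\ell,\,K_\lambda^\ell],\qquad Z^+=\C[E_\beta^\ell].
\]
For a point $x$ of $\Spec Z_0$, let $U_x$ be the fiber of $U$ at $x$. The following is due to De Concini, Kac and Procesi \cite{DK,DKP1}; see also \cite{DP1,BG}.

\begin{theorem}\label{thm:DKP} The following statements hold.
\begin{enumerate}[\upshape(a)]
\item $U^+$ is an iterated skew polynomial algebra in the $E_\beta$. It is free of finite rank over the polynomial algebra $Z^+$. The subalgebra $Z_0$ is central in $U$, and $U$ is free over $Z_0$ of rank $\ell^{\dim G}$.
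\item There is an unramified covering $\pi\colon\Spec Z_0\to B^-B$ with the following property. For each $s\in T$ there is a character $z$ of $\Lambda$ such that $\pi$ maps
\[
\mathbb A_z=\{F_\beta^\ell=0,\ K_\lambda^\ell=z(\lambda)\}\cong\Spec Z^+
\]
isomorphically onto $sN$. Degree $\beta$ in $\C[sN]$ corresponds to degree $\ell\beta$ in $Z^+$.
\item If $\pi(x)$ and $\pi(x')$ are conjugate in $G$, then $U_x\cong U_{x'}$ as algebras. \qed
\end{enumerate}
\end{theorem}

A simple $U$-module is finite-dimensional and is a module over one fiber $U_x$. Its {\it conjugacy class} is the class of $\pi(x)$.

\subsection{Multidegrees}\label{sec:mdeg}
See \cite[Chapter 8]{MS} for details. Let $J$ be the augmentation ideal of $\Z[Q]$. We identify $\bigoplus_kJ^k/J^{k+1}$ with $\Sym(Q)$ by $1-e^\beta\mapsto\beta$. The {\it content} $\cont(f)$ of $f\in\Sym(Q)$ is the greatest common divisor of its coefficients. It is multiplicative by Gauss's lemma.

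Let $A$ be a polynomial algebra on variables whose degrees $\gamma_i\in Q$ have positive height. For a finitely generated graded $A$-module $F$, put
\[
\mathsf K_A(F)=\ch(F)\,\textstyle\prod_i(1-e^{\gamma_i})\ \in\Z[Q].
\]

\begin{lemma}\label{lem:mdeg}
Let $\cV\subset\Spec A$ be an irreducible subvariety of codimension $k$ with graded ideal. Then $\mathsf K_A(\C[\cV])\in J^k$. Its class $[\cV]\in\Sym^k(Q)$ is the {\em multidegree} of $\cV$. If $F$ is a finitely generated graded $\C[\cV]$-module of generic rank $\rho$, then $\mathsf K_A(F)$ lies in $J^k$ and has class $\rho\,[\cV]$. \qed
\end{lemma}

\section{Reflective algebras at roots of unity}\label{sec:refl}

We define the reflective algebra in Section~\ref{sec:defR} and compare it with $U$ in Section~\ref{sec:fibers}. In this section and in Section~\ref{sec:all}, we assume that $\ell$ is good and prime to $|Z(G)|$. These two sections are not needed for Theorem~A.

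\subsection{Definition of the reflective algebra}\label{sec:defR}
Let $\cO=\cO_\eps(G)$ be the quantized coordinate algebra, dual to Lusztig's divided power algebra at $\eps$. It is a coquasitriangular Hopf algebra. We define its $r$-form $\mathbf r$ by taking the fractional powers of $\eps$ to be $\ell$-th roots of unity. The quantum Frobenius map embeds $\C[G]$ in $\cO$ as a central Hopf subalgebra, and $\mathbf r$ is the counit whenever one of its arguments lies in $\C[G]$.

\begin{definition}
The {\it reflective algebra} $R$ is the vector space $\cO$ with the product
\[
a\bullet b=a_{(2)}b_{(2)}\;\mathbf r\big(S(a_{(1)})a_{(3)},\,S(b_{(1)})\big).
\]
\end{definition}

By \cite[Section 7.4]{Maj}, this product is associative, and the adjoint coaction
\[
\delta\colon R\to R\otimes\cO,\qquad a\mapsto a_{(2)}\otimes S(a_{(1)})a_{(3)}
\]
is an algebra map. Up to conventions, $R$ is the algebra $R_H(\Bbbk)$ of \cite{LWY}, with $\cO$ in place of $H^*$, and $\delta$ is dual to the $H$-action used there to form crossed products. As in \cite{LWY}, an $R$-module is a vector space $M$ with a reflection $e_V\in\End(V\otimes M)$ for each $\cO$-comodule $V$, and a $K$-matrix with values in an algebra $A$ gives an algebra map $R\to A$.

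The formula for the product shows that $f\bullet a=a\bullet f=fa$ for $f\in\C[G]$. Thus $\C[G]$ is central in $R$, and $R=\cO$ as $\C[G]$-modules. We say that a module over $R$ or $\cO$ {\it lies over} $g\in G$ if $\C[G]$ acts by evaluation at $g$. The fiber of $R$ at $g$ is denoted by $R_g$.

\subsection{Fibers of the reflective algebra}\label{sec:fibers}
For $w\in W$, put
\[
e(w)=\tfrac12\big(l(w)+\rk(1-w)\big).
\]
This is an integer, and $e(w)=e(w^{-1})$. We use the following known facts.

\begin{theorem}\label{thm:known} Retain the notation above.
\begin{enumerate}[\upshape(a)]
\item {\upshape\cite{DL}} The $\C[G]$-module $\cO$ is projective of rank $\ell^{\dim G}$.
\item {\upshape\cite{DL,DP2}} Each simple $\cO$-module lying over a point of $B^-\cap BwB$ has dimension $\ell^{e(w)}$.
\item {\upshape\cite{DL,BR,GJS}} The $K$-matrix $\mathcal R_{21}\mathcal R$ defines an algebra map $\kappa\colon R\to U$ whose restriction to $\C[G]$ is $\pi^*$. For each $i$, the image of $\kappa$ contains one of $K_{\pm2\omega_i}$, and elements of the form $E_iK_\lambda$ and $F_iK_\mu$. \qed
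\end{enumerate}
\end{theorem}

See \cite{LTV} for a recent treatment of (c). Conventions in these references differ by opposite structures and by the roles of $B$ and $B^-$. If the image of $\pi$ is taken to be $BB^-$, then $B$ and $B^-$ should be interchanged in Section~\ref{sec:all}; nothing else changes.

\begin{proposition}\label{prop:R} The following statements hold.
\begin{enumerate}[\upshape(a)]
\item If $\pi(x)=g$, then $\kappa$ induces an isomorphism $R_g\cong U_x$.
\item Let $M$ be an $R$-module over $g$, and let $M'$ be an $\cO$-module over $h$. Then $\delta$ makes $M\otimes M'$ an $R$-module over $h^{-1}gh$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) In $U_x$, each $K_\lambda^\ell$ is a nonzero scalar. Since $\ell$ is odd, the subalgebra generated by either of $K_{\pm2\omega_i}$ contains $K_{\pm\omega_i}$. So $R_g\to U_x$ is onto by Theorem~\ref{thm:known}(c). Both algebras have dimension $\ell^{\dim G}$.

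(b) For $f\in\C[G]$, the element $\delta(f)$ lies in $\C[G]\otimes\C[G]$, and its value at $(g,h)$ is $f(h^{-1}gh)$.
\end{proof}

\section{An orbital variety for each conjugacy class}\label{sec:orbital}

This section concerns only the group $G$. Given a conjugacy class $C$, we construct a subvariety $\cV$ of its closure in Section~\ref{sec:constr}. We bound the content of $[\cV]$ in Section~\ref{sec:content}, and parametrize the generic point of $\cV$ in Section~\ref{sec:param}.

\subsection{Construction}\label{sec:constr}
Take $g\in C$, with Jordan decomposition $g=su$. Let $T_0$ be a maximal torus of $Z_G(g)$, and put
\[
L=Z_G(T_0),\qquad H=Z_L(s).
\]
Then $L$ is a Levi subgroup containing $g$. Its derived group is simply connected, so $H$ is connected and reductive. The group $Z_H(u)=Z_L(g)$ has $T_0$ as a central maximal torus. Therefore $T_0=Z(L)^\circ=Z(H)^\circ$, the element $u$ is distinguished in $H$, and $Z_H(u)^\circ$ is the product of $T_0$ and a unipotent group.

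Distinguished unipotent elements are even; see \cite[Sections 5.7--5.8]{Car}. So there is a parabolic subgroup $P_H=L_1\ltimes D_1$ of $H$, with Levi factor $L_1$, such that
\begin{equation}\label{eq:even}
Z_H(u)\subset P_H\qquad\text{and}\qquad P_H.u\ \text{ is open and dense in }D_1.
\end{equation}
In particular, $\dim Z_H(u)=\dim L_1$.

Choose a maximal torus of $L_1$, a Borel subgroup of $H$ between this torus and $P_H$, and a Borel subgroup $B_L$ of $L$ containing the latter. Choose also a parabolic subgroup $L\ltimes D$ of $G$ with Levi factor $L$. After conjugating $g$, we may assume that the torus is $T$ and that $B_LD=B$. Then $s\in T$ and $T_0\subset T$.

For a reductive subgroup $K\supset T$, write $N_K=N\cap K$, and let $\Phi_K^+$ be its set of positive roots. We have $N=N_L\ltimes D$ and $N_H=N_{L_1}\ltimes D_1$. Let $\pr\colon sN\to sN_L$ be the projection along $D$.

\begin{definition}
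Put $\cV_0=N_L.(sD_1)\subset sN_L$, and let $\cV\subset sN$ be the closure of $D.\cV_0$.
\end{definition}

Both sets are irreducible and $T$-stable. Let $Q_L$ be spanned by the simple roots of $L$, and $Q'$ by the other simple roots. Write $\beta\mapsto\overline\beta$ for the projection $Q=Q_L\oplus Q'\to Q'$. The weights of $T_0$ on $\fd=\operatorname{Lie}D$ are identified with the elements $\overline\beta$, for $\beta\in\Phi^+\setminus\Phi_L^+$. Let $\Xi$ be the multiset of weights of $T_0$ on the fixed space $\fd^g$. Put
\[
k_0=|\Phi_{L_1}^+|,\qquad k_1=|\Xi|.
\]
Finally, let $N'$ be the product, in a fixed order, of the root subgroups for $\Phi_L^+\setminus\Phi_H^+$.

\begin{lemma}\label{lem:V} The following statements hold.
\begin{enumerate}[\upshape(a)]
\item Conjugation is an isomorphism $N'\times sD_1\to\cV_0$. The variety $\cV_0$ is closed in $sN_L$, and is cut out by $k_0$ homogeneous coordinates whose degrees are the elements of $\Phi_{L_1}^+$.
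\item For general $x\in\cV_0$, the scheme-theoretic fiber of $\pr\colon\cV\to\cV_0$ is the orbit $D.x$. Its coordinate ring has $Q'$-graded character
\[
\frac{\prod_{\xi\in\Xi}(1-e^\xi)}{\prod_{\beta\in\Phi^+\setminus\Phi_L^+}(1-e^{\overline\beta})}.
\]
\item $\dim\cV=\nu-k_0-k_1=\frac12\dim C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the map $N'\times sN_H\to sN_L$, $(n,x)\mapsto n.x$. It is a $T$-equivariant map between affine spaces of the same dimension, whose coordinates have positive height. Its differential at $(1,s)$ is bijective, because $\beta(s)\ne1$ for $\beta\in\Phi_L^+\setminus\Phi_H^+$. By the graded Nakayama lemma, it is an isomorphism. Since $N_L=N'N_H$ and $N_H$ normalizes $sD_1$, the image of $N'\times sD_1$ is $\cV_0$.

(b) We have $\pr(v.x)=x$ for $v\in D$ and $x\in sN_L$. So the fiber of $D.\cV_0$ over $x$ is $D.x$, which is closed because $D$ is unipotent. The complement of $D.\cV_0$ in $\cV$ has smaller dimension than $\cV$, so it contains no component of a general fiber. General fibers are reduced in characteristic zero. This proves the first claim.

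By \eqref{eq:even}, a general $x\in\cV_0$ is conjugate to $g$ under $L$, which centralizes $T_0$. The orbit $D.x$ is smooth and $T_0$-stable, and a cocharacter of $T_0$ contracts it to $x$. So its coordinate ring is a graded polynomial ring, with degrees the weights of $\fd/\fd^x\cong\fd/\fd^g$.

(c) Parts (a) and (b) give $\dim\cV=(\dim N_L-k_0)+(\dim D-k_1)=\nu-k_0-k_1$. As an $L$-module, $\mathfrak g=\operatorname{Lie}L\oplus\fd\oplus\fd^*$. Hence
\[
\dim Z_G(g)=\dim Z_L(g)+2k_1=\dim L_1+2k_1=\dim T+2k_0+2k_1.
\]
Subtracting this from $\dim G=\dim T+2\nu$ gives the claim.
\end{proof}

\subsection{The content of the multidegree}\label{sec:content}
Put $b=\prod_{\xi\in\Xi}\cont(\xi)$.

\begin{proposition}\label{prop:content}
The content of the multidegree of $\cV\subset sN$ divides $b$. Every prime factor of $b$ is bad.
\end{proposition}

\begin{proof}
Let $J_L$ be the augmentation ideal of $\Z[Q_L]$, and put $\theta=\prod_{\beta\in\Phi_{L_1}^+}(1-e^\beta)$. By Lemma~\ref{lem:V}(a), we have $\mathsf K_{\C[sN_L]}(\C[\cV_0])=\theta$.

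For $\mu\in Q'$, let $F_\mu$ be the sum of the components of $\C[\cV]$ with degree in $\mu+Q_L$. Through $\pr$, it is a finitely generated graded $\C[\cV_0]$-module. Let $\rho_\mu$ be its generic rank. By Lemma~\ref{lem:mdeg},
\[
\mathsf K_{\C[sN_L]}(F_\mu)\equiv\rho_\mu e^\mu\theta\pmod{e^\mu J_L^{k_0+1}}.
\]
The series $\sum_\mu\rho_\mu e^\mu$ is the character in Lemma~\ref{lem:V}(b). Moreover,
\[
\mathsf K_{\C[sN]}(\C[\cV])=\prod_{\beta\in\Phi^+\setminus\Phi_L^+}(1-e^\beta)\cdot\sum_\mu\mathsf K_{\C[sN_L]}(F_\mu).
\]
We read this as an identity of series in the $e^\mu$ with coefficients in $\Z[Q_L]$. Since $e^\beta\equiv e^{\overline\beta}$ modulo $J_L$, and $\theta\in J_L^{k_0}$, we obtain
\begin{equation}\label{eq:leading}
\mathsf K_{\C[sN]}(\C[\cV])\equiv\theta\prod_{\xi\in\Xi}(1-e^\xi)\pmod{J_L^{k_0+1}\Z[Q]}.
\end{equation}

Expand both sides as power series in the variables $1-e^{\alpha_i}$. Every monomial in the error term has degree greater than $k_0$ in the variables belonging to $L$. The codimension of $\cV$ is $k_0+k_1$. So the component of $[\cV]$ in $\Sym^{k_0}(Q_L)\otimes\Sym^{k_1}(Q')$ is
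\[
\prod_{\beta\in\Phi_{L_1}^+}\beta\;\cdot\prod_{\xi\in\Xi}\xi .
\]
Roots are primitive in $Q$, so this component has content $b$. Hence $\cont([\cV])$ divides $b$.

Finally, each $\xi\in\Xi$ is $\overline\beta\ne0$ for some root $\beta$. If $p$ divides $\cont(\xi)$, then $Q/(Q_L+\Z\beta)\cong Q'/\Z\xi$ has $p$-torsion. So $p$ is bad.
\end{proof}

\subsection{The generic point}\label{sec:param}
Let $N_{L_1}^-$ be the maximal unipotent subgroup of $L_1$ opposite to $N_{L_1}$. The group $L_1$ centralizes $s$ and normalizes $D_1$. So we have a morphism from an affine space,
\begin{equation}\label{eq:phi}
\varphi\colon Y=N\times N_{L_1}^-\longrightarrow sN\cap C,\qquad(n,n^-)\mapsto nn^-.g .
\end{equation}
Put $\Gamma=Z_H(u)/Z(G)$, and let $a$ be the order of its component group.

\begin{proposition}\label{prop:generic} The following statements hold.
\begin{enumerate}[\upshape(a)]
\item There are a field extension $E$ of $\C(\cV)$ of degree dividing $a$, and points $t\in\overline T(E)$ and $y\in Y(E)$, such that $t.\varphi(y)$ is the generic point of $\cV$.
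\item Every prime factor of $a$ is bad.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Put $E_0=\C(\cV)$. Let $\eta\in\cV(E_0)$ be the generic point, and let $\eta_0=\pr(\eta)$. Over an algebraic closure of $E_0$, the points $\eta$ and $\eta_0$ are conjugate under $D$. The elements of $D$ carrying $\eta_0$ to $\eta$ form a torsor under a unipotent $E_0$-group. Such torsors are trivial, so $\eta=v.\eta_0$ with $v\in D(E_0)$. By Lemma~\ref{lem:V}(a), we have $\eta_0=n'.(s\eta_1)$, where $n'\in N'(E_0)$ and $\eta_1$ is the generic point of $D_1$.

Let $\overline P=P_H/Z(G)$. By \eqref{eq:even}, the function field of $\overline P/\Gamma$ is $\C(D_1)$. So $E_1=\C(\overline P/\Gamma^\circ)$ is Galois of degree $a$ over $\C(D_1)$. The generic fiber of $\overline P\to\overline P/\Gamma^\circ$ is a $\Gamma^\circ$-torsor over $E_1$. The group $\Gamma^\circ$ is the product of a split torus and a unipotent group. So this torsor is trivial, and its $E_1$-points are dense.

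The open subset $\overline T\,N_HN_{L_1}^-$ of $\overline P$ meets the generic fiber. It therefore contains an $E_1$-point $t\,n_1n^-$ that carries $u$ to $\eta_1$. Let $E$ be a compositum of $E_0$ and $E_1$ over $\C(D_1)$. Then $[E:E_0]$ divides $a$, and
\[
\eta=vn'\,t\,n_1n^-.g=t\,n\,n^-.g\qquad\text{for }n=(t^{-1}vn't)\,n_1\in N(E).
\]

(b) There is an exact sequence
\[
\pi_0\big(Z(H)/Z(G)\big)\to\pi_0(\Gamma)\to\pi_0\big(Z_H(u)/Z(H)\big)\to1 .
\]
The first group is dual to the torsion subgroup of $Q/\Z\Phi_H^+$, so its order has only bad prime factors. The last is the component group of a unipotent centralizer in the adjoint group of $H$. It is a product over the simple factors of $H$. The factor is trivial in type $A$, and is a $2$-group in types $B,C,D$. In the exceptional types it is a symmetric group $S_k$, with $k\le4$ except that $k=5$ may occur in $E_8$; see \cite[Section 13.1]{Car}. Primes that are bad for $H$ are bad for $G$, so the claim follows.
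\end{proof}

\section{Dimensions of modules over the big cell}\label{sec:big}

Here we prove Theorem~A. Section~\ref{sec:rank} gives a divisibility property of ranks of $U^+$-modules. In Section~\ref{sec:families} we spread a simple module over the variety $\cV$. The two are combined in Section~\ref{sec:proof}. We identify $\Spec Z^+$ with $sN$ as in Theorem~\ref{thm:DKP}(b).

\subsection{Ranks of $U^+$-modules}\label{sec:rank}

\begin{proposition}\label{prop:rank}
Let $\cV\subset sN$ be any irreducible $T$-stable closed subvariety. Let $X$ be a finitely generated $U^+$-module that is annihilated by the ideal of $\cV$ and has generic rank $\rho$ over $\C[\cV]$. Then $\ell^{\dim\cV}$ divides $\rho\cdot\cont([\cV])$.
\end{proposition}

\begin{proof}
We first reduce to the case where $X$ is $Q$-graded. Write $X=F/I$, with $F$ a free $U^+$-module of finite rank. Fix a total order on $Q$ that is compatible with addition and refines the height. Let $I'$ be the span of the highest homogeneous components of the elements of $I$. Then $I'$ is a graded submodule, and we put $X'=F/I'$. The ideal of $\cV$ is graded, so it annihilates $X'$.

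Let $F_{\le m}$ be the part of $F$ of height at most $m$. The spaces $I\cap F_{\le m}$ and $I'\cap F_{\le m}$ have the same dimension. Hence so do the images of $F_{\le m}$ in $X$ and in $X'$. These images form good filtrations over $\C[\cV]$, because $F$ is finite over $Z^+$. The dimension of either image, divided by $\dim\C[\cV]_{\le m}$, tends to the generic rank as $m\to\infty$. Thus $X'$ also has generic rank $\rho$, and we may assume that $X$ is graded.

By Theorem~\ref{thm:DKP}(a), the algebra $U^+$ is connected graded, Noetherian and of finite global dimension. So $X$ has a finite resolution by finitely generated graded free modules. This gives $f\in\Z[Q]$ with
\[
\ch(X)=\frac{f}{\prod_{\beta\in\Phi^+}(1-e^\beta)}.
\]
The variables of $Z^+$ have degrees $\ell\beta$. Therefore
\begin{equation}\label{eq:two}
\mathsf K_{Z^+}(X)=f\cdot\prod_{\beta\in\Phi^+}\big(1+e^\beta+\dots+e^{(\ell-1)\beta}\big).
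\end{equation}

Let $k=\nu-\dim\cV$. The substitution $e^\beta\mapsto e^{\ell\beta}$ acts on $\Sym^k(Q)$ by $\ell^k$. So by Lemma~\ref{lem:mdeg}, the left side of \eqref{eq:two} lies in $J^k$ and has class $\rho\,\ell^k[\cV]$. The product on the right side is congruent to $\ell^\nu$ modulo $J$. Since $\Sym(Q)$ is torsion-free, $f$ lies in $J^k$, and its class $\overline f\in\Sym^k(Q)$ satisfies $\rho\,\ell^k[\cV]=\ell^\nu\overline f$. That is,
\[
\rho\,[\cV]=\ell^{\dim\cV}\,\overline f .
\]
Taking contents completes the proof.
\end{proof}

\subsection{Families of simple modules}\label{sec:families}

\begin{lemma}\label{lem:family}
Let $Y$ be an affine space. Let $\cA$ be a $\C[Y]$-algebra, free of finite rank, whose fibers at closed points are all isomorphic to an algebra $A_0$. If $A_0$ has a simple module of dimension $n$, then $\cA$ has a module that is projective of rank $n$ over $\C[Y]$.
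\end{lemma}

\begin{proof}
Consider the trace form of the regular representation of $\cA$. In characteristic zero, its kernel on each fiber is the Jacobson radical. So the form has constant rank. Since $Y$ is reduced, its kernel $I$ is a direct summand of $\cA$ as a $\C[Y]$-module, and commutes with passage to fibers. It is also a two-sided ideal.

The algebra $\cA/I$ is projective over $\C[Y]$ and has semisimple fibers. So it is an Azumaya algebra over its center, and the center is finite \'etale over $\C[Y]$. As $Y$ is simply connected, $\cA/I$ is a product of Azumaya algebras over $\C[Y]$. The Brauer group of a polynomial ring over $\C$ is trivial \cite{AG}. Hence each factor is the endomorphism algebra of a projective $\C[Y]$-module. The ranks of these modules are the dimensions of the simple $A_0$-modules.
\end{proof}

The grading of $U$ acts on $\mathbb A_z$ through the $\ell$-th power map of $\overline T$. The next lemma shows that no $\ell$-th roots need to be adjoined in order to move a module by $\overline T$.

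\begin{lemma}\label{lem:torus}
Let $E\supset\C$ be a field, and take $x\in\mathbb A_z(E)$ and $t\in\overline T(E)$. Suppose that $U\otimes E$ has a module $M$ of dimension $n$ over $E$ on which $Z_0$ acts through $x$. Then it has one on which $Z_0$ acts through $t.x$.
\end{lemma}

\begin{proof}
The $K_\lambda$ commute, and $K_\lambda^\ell$ acts by $z(\lambda)\in\C^\times$. So $M$ is a direct sum of eigenspaces for the characters $\gamma$ of $\Lambda$ with $\gamma^\ell=z$. Since the $d_i$ are prime to $\ell$, the map $\mu\mapsto\eps^{(\mu,-)}$ identifies $Q/\ell Q$ with the characters of $\Lambda$ of order dividing $\ell$. Fixing one $\gamma$, we obtain a $Q/\ell Q$-grading of $M$ that is compatible with the grading of $U$.

Choose a set $\Sigma\subset Q$ of representatives for $Q/\ell Q$. Let $v\in U$ have degree $\beta$, and let $m\in M$ have degree $\mu\in\Sigma$. Let $\mu'\in\Sigma$ represent $\mu+\beta$, and define
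\[
v\ast m=t\big((\mu+\beta-\mu')/\ell\big)\;vm .
\]
When two such operators are composed, the arguments of $t$ add, and the intermediate representative cancels. So $\ast$ is an action of $U$. An element of $Z_0$ of degree $\ell\beta$ now acts by $t(\beta)$ times its former value. By Theorem~\ref{thm:DKP}(b), the new point is $t.x$.
\end{proof}

\subsection{Proof of the conjecture for good $\ell$}\label{sec:proof}

\begin{theorem}\label{thm:main}
There is a positive integer $c$, depending only on $G$ and having only bad prime factors, with the following property. For every simple $U$-module $M$ with conjugacy class $C$,
\[
\ell^{\frac12\dim C}\ \text{ divides }\ c\cdot\dim M .
\]
In particular, if $\ell$ is good, then $\ell^{\frac12\dim C}$ divides $\dim M$.
\end{theorem}

\begin{proof}
Put $n=\dim M$. Take $g=su$, $\cV$, $a$, $b$ and $\varphi\colon Y\to sN\cap C$ as in Section~\ref{sec:orbital}. Identify $sN$ with $\mathbb A_z\subset\Spec Z_0$, and let $\cA=U\otimes_{Z_0}\C[Y]$ be the pullback of $U$ along $\varphi$.

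By Theorem~\ref{thm:DKP}(c), every closed fiber of $\cA$ is isomorphic to the fiber of $U$ that acts on $M$. So by Lemma~\ref{lem:family}, there is an $\cA$-module that is projective of rank $n$ over $\C[Y]$.

Take $E$, $t$ and $y$ as in Proposition~\ref{prop:generic}(a). Specialize this $\cA$-module at $y$, and apply Lemma~\ref{lem:torus} with $t$. We obtain a $U\otimes E$-module $\widetilde M$ of dimension $n$ over $E$, on which $Z^+$ acts through
\[
Z^+\to\C[\cV]\subset\C(\cV)\subset E .
\]
Let $X$ be the $U^+$-submodule of $\widetilde M$ generated by a basis over $\C(\cV)$. It is annihilated by the ideal of $\cV$, and its generic rank is $n\,[E:\C(\cV)]$.

By Proposition~\ref{prop:rank} and Lemma~\ref{lem:V}(c),
\[
\ell^{\frac12\dim C}\ \text{ divides }\ n\,[E:\C(\cV)]\cdot\cont([\cV]).
\]
By Propositions~\ref{prop:content} and~\ref{prop:generic}, the right side divides $abn$, and $ab$ has only bad prime factors.

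There are finitely many possibilities for $H\supset T$, for the class of $u$ in $H$, and for $\Xi$. So $ab$ takes finitely many values as $C$ varies, and we let $c$ be their least common multiple.
\end{proof}

\begin{corollary}
Let $\ell$ be good, let $\pi(x)\in C$, and put $m=\ell^{\frac12\dim C}$. Then $U_x$ is isomorphic to the algebra of $m\times m$ matrices over an algebra of dimension $\ell^{\dim G-\dim C}$.
\end{corollary}

\begin{proof}
The multiplicity of an indecomposable projective in the regular $U_x$-module is the dimension of its simple quotient. So the regular module is a direct sum of $m$ copies of one module. Now take endomorphism algebras.
\end{proof}

\subsection{Examples}

\begin{example}
In type $A$ there are no bad primes, so $a=b=1$ for every class. The conjecture therefore holds for $SL_n$ and every odd $\ell>1$, including those $\ell$ that are small or share a factor with $n$.
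\end{example}

\begin{example}
Let $G=Sp_4$, with short simple root $\alpha$ and long simple root $\beta$. Let $g\ne1$ lie in the root subgroup of $\beta$, so that $\dim C=4$. Here $L=H$ has roots $\pm\beta$, and $L_1=T$. The space $\fd^g$ is spanned by the root vectors for $\alpha+\beta$ and $2\alpha+\beta$. Thus $\Xi=\{\alpha,2\alpha\}$, $b=2$ and $a=1$.

The surface $\cV\subset N$ is cut out by a coordinate of degree $\alpha$ and a quadric of degree $2\alpha+2\beta$. So $[\cV]=2\alpha^2+2\alpha\beta$, in agreement with \eqref{eq:leading}. We conclude that $\ell^2$ divides $2\dim M$, and hence divides $\dim M$.
\end{example}

\section{Modules over the reflective algebra at arbitrary points}\label{sec:all}

We return to the hypotheses of Section~\ref{sec:refl}. Theorem~B is proved in Section~\ref{sec:transport} by conjugating modules into the big cell. Its consequences for $K$-matrices are given in Section~\ref{sec:K}.

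\subsection{Conjugation into the big cell}\label{sec:transport}

\begin{lemma}\label{lem:move}
For $g\in B^-wB$, there is $h\in B^-\cap Bw^{-1}B$ such that $h^{-1}gh\in B^-B$.
\end{lemma}

\begin{proof}
Consider the following two open subsets of the irreducible variety $Bw^{-1}B$:
\[
\Omega_1=\{k: k\in B^-B\},\qquad\Omega_2=\{k: gk\in B^-B\}.
\]
The first is nonempty, because every Schubert cell meets the opposite big cell. Write $g=b^-\dot wb'$, with $b^-\in B^-$ and $b'\in B$. Then $b'^{-1}\dot w^{-1}$ lies in $\Omega_2$.

So there is $k\in\Omega_1\cap\Omega_2$. Write $k=hb''$, with $h\in B^-$ and $b''\in B$. Then $h\in B^-\cap Bw^{-1}B$ and $gh\in B^-B$. Since $h^{-1}\in B^-$, we get $h^{-1}gh\in B^-B$.
\end{proof}

For $g\in B^-wB$ with conjugacy class $C$, put
\[
d(g)=\tfrac12\dim C-e(w).
\]

\begin{lemma}\label{lem:spherical}
We have $d(g)\ge0$. If $d(g)=0$, then $C$ is spherical.
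\end{lemma}

\begin{proof}
The element $g$ lies in $Bw'B$ for some $w'\ge w$. A covering relation in the Bruhat order raises the length by one, and changes $\rk(1-w)$ by at most one. So $e(w')\ge e(w)$. By \cite[Theorem 5]{CCC}, a class that meets $Bw'B$ has dimension at least $2e(w')$, and is spherical if equality holds.
\end{proof}

\begin{theorem}\label{thm:all}
If $M$ is a finite-dimensional $R$-module lying over $g\in G$, then $\ell^{d(g)}$ divides $\dim M$.
\end{theorem}

\begin{proof}
Let $g\in B^-wB$, and choose $h$ as in Lemma~\ref{lem:move}. By Theorem~\ref{thm:known}(a,b), there is an $\cO$-module $M'$ over $h$ of dimension $\ell^{e(w)}$.

By Proposition~\ref{prop:R}(b), the $R$-module $M\otimes M'$ lies over $h^{-1}gh\in B^-B\cap C$. By Proposition~\ref{prop:R}(a), it is a module over a fiber $U_x$ with $\pi(x)\in C$. Applying Theorem~\ref{thm:main} to its composition factors, we find that $\ell^{\frac12\dim C}$ divides $\ell^{e(w)}\dim M$.
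\end{proof}

\begin{remark}
When $w$ is an involution, $2d(g)$ is the dimension of the symplectic leaf through $g$ for the Semenov-Tian-Shansky Poisson structure; see \cite{EL}. In that case Theorem~\ref{thm:all} has the same form as the original conjecture. For other $w$, we do not claim that the exponent is the best possible.
\end{remark}

\subsection{Consequences for $K$-matrices}\label{sec:K}

\begin{corollary}\label{cor:spherical} The following statements hold.
\begin{enumerate}[\upshape(a)]
\item Suppose that $R$ has a module over $g$ whose dimension is finite and not divisible by $\ell$. Then the conjugacy class of $g$ is spherical. In particular, the restriction of any character of $R$ to $\C[G]$ is evaluation at a point of a spherical class.
\item Let $A$ be an algebra with a $K$-matrix, that is, with an algebra map $R\to A$. Suppose that the image of $\C[G]$ is central in $A$. Then every finite-dimensional simple $A$-module $M$ lies over a point $g\in G$, and $\ell^{d(g)}$ divides $\dim M$.
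\end{enumerate}
\end{corollary}

\begin{proof}
For (a), Theorem~\ref{thm:all} forces $d(g)=0$, and Lemma~\ref{lem:spherical} applies. For (b), Schur's lemma provides the point $g$. Then apply Theorem~\ref{thm:all} to the restriction of $M$ to $R$.
\end{proof}

\begin{thebibliography}{DKP2}

\bibitem[AG]{AG} M. Auslander and O. Goldman, {\it The Brauer group of a commutative ring}, Trans. Amer. Math. Soc. 97 (1960).

\bibitem[BR]{BR} S. Baseilhac and P. Roche, {\it Unrestricted quantum moduli algebras, II: Noetherianity and simple fraction rings at roots of 1}, SIGMA 20 (2024).

\bibitem[BMR]{BMR} R. Bezrukavnikov, I. Mirkovi\'c and D. Rumynin, {\it Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. 167 (2008).

\bibitem[BG]{BG} K. A. Brown and K. R. Goodearl, {\it Lectures on Algebraic Quantum Groups}, Birkh\"auser, 2002.

\bibitem[Can]{Can} N. Cantarini, {\it Mod-$p$ reduction for quantum groups}, J. Algebra 202 (1998).

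\bibitem[CCC]{CCC} N. Cantarini, G. Carnovale and M. Costantini, {\it Spherical orbits and representations of $U_\eps(\mathfrak g)$}, Transform. Groups 10 (2005).

\bibitem[Car]{Car} R. W. Carter, {\it Finite Groups of Lie Type: Conjugacy Classes and Complex Characters}, Wiley, 1985.

\bibitem[DM]{DM} K. De Commer and S. T. Moore, {\it Representation theory of the reflection equation algebra I: A quantization of Sylvester's law of inertia}, arXiv preprint.

\bibitem[DK]{DK} C. De Concini and V. G. Kac, {\it Representations of quantum groups at roots of 1}, Progr. Math. 92, Birkh\"auser, 1990.

\bibitem[DKP1]{DKP1} C. De Concini, V. G. Kac and C. Procesi, {\it Quantum coadjoint action}, J. Amer. Math. Soc. 5 (1992).

\bibitem[DKP2]{DKP2} C. De Concini, V. G. Kac and C. Procesi, {\it Some remarkable degenerations of quantum groups}, Comm. Math. Phys. 157 (1993).

\bibitem[DL]{DL} C. De Concini and V. Lyubashenko, {\it Quantum function algebra at roots of 1}, Adv. Math. 108 (1994).

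\bibitem[DP1]{DP1} C. De Concini and C. Procesi, {\it Quantum groups}, Lecture Notes in Math. 1565, Springer, 1993.

\bibitem[DP2]{DP2} C. De Concini and C. Procesi, {\it Quantum Schubert cells and representations at roots of 1}, in: Algebraic Groups and Lie Groups, Cambridge Univ. Press, 1997.

\bibitem[EL]{EL} S. Evens and J.-H. Lu, {\it Poisson geometry of the Grothendieck resolution of a complex semisimple group}, Mosc. Math. J. 7 (2007).

\bibitem[GJS]{GJS} I. Ganev, D. Jordan and P. Safronov, {\it The quantum Frobenius for character varieties and multiplicative quiver varieties}, J. Eur. Math. Soc. (2025).

\bibitem[Jos]{Jos} A. Joseph, {\it On the variety of a highest weight module}, J. Algebra 88 (1984).

\bibitem[KS]{KS} S. Kolb and J. V. Stokman, {\it Reflection equation algebras, coideal subalgebras, and their centres}, arXiv:0812.4459.

\bibitem[Kre]{Kre} K. Kremnizer, {\it Proof of the De Concini--Kac--Procesi conjecture}, arXiv preprint, 2006.

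\bibitem[LWY]{LWY} R. Laugwitz, C. Walton and M. Yakimov, {\it Reflective centers of module categories and quantum $K$-matrices}, arXiv preprint, 2023.

\bibitem[LTV]{LTV} I. Losev, A. Tsymbaliuk and T. Vu, {\it On De Concini--Kac forms of quantum groups}, arXiv:2601.06696.

\bibitem[Maj]{Maj} S. Majid, {\it Foundations of Quantum Group Theory}, Cambridge Univ. Press, 1995.

\bibitem[MS]{MS} E. Miller and B. Sturmfels, {\it Combinatorial Commutative Algebra}, Springer, 2005.

\bibitem[Pre]{Pre} A. Premet, {\it Irreducible representations of Lie algebras of reductive groups and the Kac--Weisfeiler conjecture}, Invent. Math. 121 (1995).

\bibitem[Sev1]{Sev1} A. Sevostyanov, {\it Representations of quantum groups at roots of unity, Whittaker vectors and $q$-W algebras}, J. Algebra 511 (2018).

\bibitem[Sev2]{Sev2} A. Sevostyanov, {\it Q-W-algebras, Zhelobenko operators and a proof of De Concini--Kac--Procesi conjecture}, arXiv preprint, 2021.

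\bibitem[SS]{SS} T. A. Springer and R. Steinberg, {\it Conjugacy classes}, Lecture Notes in Math. 131, Springer, 1970.

\bibitem[Tan]{Tan} T. Tanisaki, {\it Quantized flag manifolds and non-restricted modules over quantum groups at roots of unity}, arXiv preprint, 2021.

\bibitem[Tik]{Tik} A. Tikaradze, {\it On the Azumaya locus of almost commutative algebras}, Proc. Amer. Math. Soc. 139 (2011).

\end{thebibliography}

\end{document}
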